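\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZB}{\mathcal{Z}}
\newcommand{\sub}{\sqsubseteq}

\begin{document}

\title[The number of unconditional bases]{On the number of unconditional bases of a Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a superreflexive Banach space which has exactly two normalized unconditional bases up to equivalence and permutation, and a weak Hilbert space which has exactly $\aleph_0$. Thus Hennefeld's alternative ``one or uncountably many'' fails once permutations are allowed. Among quasi-Banach spaces, every positive integer occurs as the number of unconditional bases. The finite counts rest on the cancellation theorem for powers of unconditional bases that Albiac and Ansorena derived from the marriage lemma.
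\end{abstract}

\maketitle

\section{Introduction and background}

\noindent How many essentially different normalized bases of a given kind can an infinite-dimensional Banach space have? If bases are compared up to equivalence, the answers are classical. A space with a Schauder basis has a continuum of them \cite{PS}. The spaces $c_0$, $\ell_1$ and $\ell_2$ are the only ones with a single unconditional basis \cite{LP,LZ}, and Hennefeld \cite{Hen} proved in 1973 that every other space with an unconditional basis has uncountably many. Symmetric bases behave differently: in 1981 Read \cite{Read} built a space with exactly two.

Hennefeld's count treats the reorderings of one basis as different bases. Since the work of Edelstein and Wojtaszczyk \cite{EW} and the \emph{Memoir} of Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT}, it has been customary to identify them. Let $\nu(X)$ be the number of normalized unconditional bases of $X$ up to equivalence and permutation. Many spaces with $\nu(X)=1$ are now known. They include $c_0(\ell_1)$, $\ell_1(\ell_2)$ and the $2$-convexified Tsirelson space \cite{BCLT}, Tsirelson's space \cite{CK}, the Hardy spaces $H_p$ for $p<1$ \cite{Woj}, and Gowers' solution to the hyperplane problem \cite{AA26}. The spaces of finite genus of \cite{BCLT,CL} belong to this list too. To our knowledge, however, no Banach or quasi-Banach space was known to satisfy $1<\nu(X)\le\aleph_0$, so that the permutative counterpart of the theorems of Hennefeld and Read was undecided.

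\begin{question}\label{q:main}
Must a space with more than one unconditional basis up to permutation have uncountably many? In particular, is there a Banach space with exactly two?
\end{question}

We answer this question. There is a superreflexive Banach space with $\nu(X)=2$ (Theorem~\ref{thm:two}), and there is a weak Hilbert space with $\nu(X)=\aleph_0$ (Theorem~\ref{thm:countable}). For every $n\ge 2$ there is a quasi-Banach space with $\nu(X)=n$ (Theorem~\ref{thm:n}). We do not decide whether the values $3,4,\dots$ are attained by locally convex spaces.

Two combinatorial principles are at the root of the argument. We write $\BB\sim\UU$ if the bases $\BB$ and $\UU$ are permutatively equivalent, and $\BB\sub\UU$ if $\BB$ is permutatively equivalent to a subbasis of $\UU$.

\begin{theorem}[\cite{Wojto,Woj}]\label{thm:SB}
If two unconditional bases of quasi-Banach spaces satisfy $\BB\sub\UU$ and $\UU\sub\BB$, then $\BB\sim\UU$.
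\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3]{AA}}]\label{thm:cancel}
If two unconditional bases of quasi-Banach spaces satisfy $\BB^s\sub\UU^s$ for some $s\in\NN$, then $\BB\sub\UU$.
\end{theorem}

Albiac and Ansorena obtained Theorem~\ref{thm:cancel} from the Hall--K\"onig lemma, and they used it to prove uniqueness theorems. We use it to list all the bases of spaces where uniqueness fails. Our spaces $X$ contain a complemented subspace $Z$ that leaves no trace on the subbases of the canonical basis $\BB$. Cancellation forces every unconditional basis of $X$ to contain a whole copy of $\BB$. The only freedom left is how much of $Z$ the basis displays.

Section~\ref{sec:scheme} turns this idea into a counting scheme. Section~\ref{sec:sums} contains two lemmas on sums of Euclidean spaces. They are applied in Sections~\ref{sec:two} and \ref{sec:countable} to the intersection of a space with few operators and a weighted $\ell_2$-space. Intersections with weighted $\ell_2$-spaces go back to Rosenthal \cite{Ros}, and the use of spaces with few operators in uniqueness problems comes from \cite{AA26}. The quasi-Banach examples are built in Section~\ref{sec:quasi}. Behind all the examples lies an alternative between vectors that peak and vectors that are spread out, which has a precedent in Kalton's study of nonlocally convex Orlicz spaces \cite{Kal}.

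Scalars are real, and bases are unconditional and semi-normalized. Subbases may be finite or empty. The closed span of $\BB$ is $[\BB]$, the natural basis of $[\BB]\oplus[\UU]$ is $\BB\oplus\UU$, and $\BB^s$ is the sum of $s$ copies of $\BB$. A basis that is partitioned into finitely many subbases is permutatively equivalent to their sum. For $0\le m\le\infty$ we denote by $\EE_m$ the unit vector basis of $\ell_2^m$, and we put $\EE=\EE_\infty$. The symbol $\Av$ stands for the average over independent signs $\varepsilon_j$.

An unconditional basic sequence $(y_j)$ in $Y$ is \emph{complemented} if there are biorthogonal functionals $(y_j^*)$, called \emph{projecting functionals}, such that $x\mapsto\sum_j y_j^*(x)y_j$ is a bounded operator on $Y$. In that case there is a constant $K$ such that
\begin{equation}\label{eq:K}
\Big\Vert\sum_j\lambda_j\,y_j^*(x)\,y_j\Big\Vert\le K\Vert x\Vert,\qquad x\in Y,\ |\lambda_j|\le1.
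\end{equation}
In particular, $(y_j^*)$ is bounded and every subfamily of $(y_j)$ is complemented.

\section{A scheme for counting unconditional bases}\label{sec:scheme}

\noindent Let us call two bases \emph{unrelated} if no infinite subbasis of one is permutatively equivalent to a subbasis of the other.

\begin{lemma}\label{lem:discard}
Suppose that $\BB^2\sim\BB$, that $\BB\sub\VV\oplus\WW$, and that $\BB$ and $\WW$ are unrelated. Then $\BB\sub\VV$.
\end{lemma}

\begin{proof}
Only finitely many vectors of $\BB$, say $r$, are sent to $\WW$. Since $\BB\sim\BB^{r+1}$, we can partition $\BB$ into $r+1$ subbases permutatively equivalent to $\BB$. One of them avoids those $r$ vectors.
\end{proof}

The next theorem is modelled on the uniqueness criterion \cite[Theorem 3.9]{AA}.

\begin{theorem}\label{thm:scheme}
Let $\BB$ and $\ZB$ be unconditional bases of infinite-dimensional quasi-Banach spaces $X$ and $Z$. Suppose that:
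\begin{enumerate}
\item[(i)] $\BB^2\sim\BB$, and $\WW^2\sim\WW$ for every infinite subbasis $\WW$ of $\ZB$;
\item[(ii)] $Z$ is isomorphic to a complemented subspace of $X$, but $\BB$ and $\ZB$ are unrelated;
\item[(iii)] if $\VV$ and $\WW$ are subbases of $\BB$ and $\ZB$ respectively, and $\UU$ is an unconditional basis of $[\VV]\oplus[\WW]$, then $\UU\sub(\VV\oplus\ZB)^s$ for some $s\in\NN$.
\end{enumerate}
Then the unconditional bases of $X$ are, up to permutative equivalence, the bases $\BB\oplus\WW$ with $\WW$ a subbasis of $\ZB$. If the infinite subbases of $\ZB$ fall into $h$ permutative equivalence classes, then $\nu(X)=h+1$.
\end{theorem}

\begin{proof}
Let $\WW$ be a subbasis of $\ZB$. If it is finite, then $\BB\sub\BB\oplus\WW\sub\BB^2\sim\BB$, whence $\BB\oplus\WW\sim\BB$ by Theorem~\ref{thm:SB}. If it is infinite, then $[\WW]$ is isomorphic to its square and to a complemented subspace of $X$, whence $X\oplus[\WW]\approx X$. In both cases $\BB\oplus\WW$ is equivalent to a basis of $X$.

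Conversely, let $\UU$ be an unconditional basis of $X$. By (iii) and (i) we have $\UU\sub\BB\oplus\ZB$. So $\UU\sim\VV\oplus\WW$ for some subbases $\VV$ of $\BB$ and $\WW$ of $\ZB$. Now $\BB$ is equivalent to a basis of $[\VV]\oplus[\WW]$, and (iii) gives $s$ with
\[
\BB\sub\VV^s\oplus\ZB^s\sim\VV^s\oplus\ZB.
\]
By Lemma~\ref{lem:discard}, $\BB^s\sim\BB\sub\VV^s$. Theorem~\ref{thm:cancel} yields $\BB\sub\VV$, and Theorem~\ref{thm:SB} yields $\VV\sim\BB$. Thus $\UU\sim\BB\oplus\WW$.

Finally, suppose that $\BB\oplus\WW\sim\BB\oplus\WW'$, where $\WW$ and $\WW'$ are subbases of $\ZB$ and $\WW$ is infinite. By Lemma~\ref{lem:discard}, $\WW\sub\WW'$. Hence $\WW'$ is infinite, and by symmetry $\WW'\sub\WW$. Therefore $\WW\sim\WW'$.
\end{proof}

\section{Complemented basic sequences in sums of Euclidean spaces}\label{sec:sums}

\noindent Let $L$ be a Banach sequence space whose unit vectors $(e_k)_{k=1}^\infty$ form a semi-normalized $1$-unconditional basis. Given a sequence $d=(d_k)$ of nonnegative integers, put
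\[
L(d)=\Big(\bigoplus_{k=1}^\infty\ell_2^{d_k}\Big)_L,
\]
and let $\BB(d)=(e_{k,i})_{k\in\NN,\,1\le i\le d_k}$ be its canonical basis. We call $\ell_2^{d_k}$ the $k$th \emph{level} and denote its Euclidean norm by $|\cdot|$. Up to permutative equivalence, the subbases of $\BB(d)$ are the bases $\BB(d')$ with $d'\le d$. Moreover, $\BB(sd)\sim\BB(d)^s$.

We work in $Y=L(d)\oplus_2\ell_2$. Let $Q_k$ be the projection of $Y$ onto the $k$th level, let $Q_A=\sum_{k\in A}Q_k$, and let $\hat x=(|Q_kx|)_k\in L$ for $x\in Y$. If the vectors $x_i\in L(d)$ live on pairwise disjoint sets of levels, then $(x_i)$ is isometrically equivalent to $(\hat x_i)$.

Throughout this section $(y_j)$ is a complemented unconditional basic sequence in $Y$, with projecting functionals $(y_j^*)$ satisfying \eqref{eq:K}. Set
\[
\varphi_j(k)=y_j^*(Q_ky_j),\qquad \varphi_j(A)=\sum_{k\in A}\varphi_j(k).
\]
Each $\varphi_j$ is absolutely summable, by unconditionality. From \eqref{eq:K} we get
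\begin{equation}\label{eq:count}
\sum_j|\varphi_j(k)|\le\sum_{i=1}^{d_k}\sum_j|y_j^*(e_{k,i})|\,|e_{k,i}^*(y_j)|\le Kd_k.
\end{equation}
The next two lemmas are variants of the diagonal and large coefficient arguments of \cite{BCLT,KLW,CK}.

\begin{lemma}\label{lem:cut}
If the finite sets $A_j\subseteq\NN$ are pairwise disjoint and $\inf_j|\varphi_j(A_j)|>0$, then $(Q_{A_j}y_j)$ is equivalent to $(y_j)$.
\end{lemma}

\begin{proof}
Put $u_j=Q_{A_j}y_j$, and let $j$ range over a finite set. The operators $D_\varepsilon=\sum_j\varepsilon_jQ_{A_j}$ and $M_\varepsilon=\sum_j\varepsilon_j\,y_j^*\otimes y_j$ have norms at most $1$ and $K$. Since both sequences are unconditional, the lemma follows from the identities
\[
\sum_ja_ju_j=\Av\, D_\varepsilon\Big(\sum_j\varepsilon_ja_jy_j\Big),\qquad
\sum_ja_j\varphi_j(A_j)y_j=\Av\, M_\varepsilon\Big(\sum_j\varepsilon_ja_ju_j\Big).\qedhere
\]
\end{proof}

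\begin{lemma}\label{lem:peak}
Suppose that there are $\delta>0$ and levels $k(j)$ with $|\varphi_j(k(j))|\ge\delta$ for all $j$. Then $(y_j)\sim\BB(d')$ for some $d'\le(K/\delta)\,d$.
\end{lemma}

\begin{proof}
Let $J_k=\{j\colon k(j)=k\}$ and $d_k'=|J_k|$. By \eqref{eq:count}, $\delta d_k'\le Kd_k$. For a finitely supported family of scalars $a=(a_j)$ put
\[
\tilde a=\Big(\Big(\sum_{j\in J_k}a_j^2\Big)^{1/2}\Big)_{k=1}^\infty .
\]
We must show that $\Vert\sum_ja_jy_j\Vert$ is equivalent to $\Vert\tilde a\Vert_L$.

The Euclidean norms of $Q_{k(j)}y_j$ and of the restriction of $y_j^*$ to the level $k(j)$ are bounded above, and their product is at least $\delta$. So both are bounded away from zero. By unconditionality, convexity, and the Khintchine--Kahane inequality in Hilbert space,
\begin{align*}
\Big\Vert\sum_ja_jy_j\Big\Vert
&\gtrsim\Av\Big\Vert\Big(\Big|\sum_j\varepsilon_ja_jQ_ky_j\Big|\Big)_k\Big\Vert_L
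\ge\Big\Vert\Big(\Av\Big|\sum_j\varepsilon_ja_jQ_ky_j\Big|\Big)_k\Big\Vert_L\\
&\gtrsim\Big\Vert\Big(\Big(\sum_ja_j^2|Q_ky_j|^2\Big)^{1/2}\Big)_k\Big\Vert_L\gtrsim\Vert\tilde a\Vert_L.
\end{align*}
The sequence $(y_j^*)$ is unconditional by \eqref{eq:K}, and the same computation in $Y^*$ gives $\Vert\sum_jb_jy_j^*\Vert\gtrsim\Vert\tilde b\Vert_{L^*}$.

Let $x^*$ be a norming functional for $y=\sum_ja_jy_j$. Put $b_j=x^*(y_j)$ if $a_j\ne0$, and $b_j=0$ otherwise. By \eqref{eq:K}, $\Vert\sum_jb_jy_j^*\Vert\le K$. Hence
\[
\Vert y\Vert=\sum_ja_jb_j\le\Vert\tilde a\Vert_L\Vert\tilde b\Vert_{L^*}\lesssim\Vert\tilde a\Vert_L.\qedhere
\]
\end{proof}

\section{A Banach space with exactly two unconditional bases}\label{sec:two}

\noindent The first space with an unconditional basis on which every operator is diagonal plus strictly singular was that of Gowers \cite{Gow,GM}. We use the version due to Argyros, Beanland and Raikoftsalis.

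\begin{theorem}[\cite{ABR}]\label{thm:ABR}
There is a weak Hilbert space $G$, with a normalized $1$-unconditional basis, such that every operator on every block subspace of $G$ is the sum of a strictly singular operator and the restriction of an operator which is diagonal with respect to the basis of $G$.
\end{theorem}

We regard $G$ as a sequence space. Its norm is generated from the supremum norm by repeatedly taking suprema and weighted $\ell_2$-sums of norms of restrictions (see \cite[Section 2]{ABR}), so $G$ is $2$-convex with constant one. Being weak Hilbert, it is superreflexive \cite{Pis}, hence $q$-concave for some $2\le q<\infty$. The lattice $G(\ell_2)$ is then $2$-convex and $q$-concave. Consequently it is superreflexive and has type $2$ (see \cite[Section 1.f]{LT}).

\begin{lemma}\label{lem:G}
If $(g_i)$ is a semi-normalized block basic sequence in $G$, then $(g_{2i-1})$ and $(g_{2i})$ are not equivalent.
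\end{lemma}

\begin{proof}
Otherwise $Tg_{2i-1}=g_{2i}$ and $Tg_{2i}=0$ define a bounded operator on $[g_i\colon i\in\NN]$, which is an isomorphism on $F=[g_{2i-1}\colon i\in\NN]$. Write $T=D+S$ with $D$ diagonal and $S$ strictly singular. Let $P$ be the coordinate projection onto the union of the supports of the vectors $g_{2i}$. Since $PD$ vanishes on $F$, we have $T=PT=PS$ on $F$, which is absurd.
\end{proof}

Let $\theta\in\{0,1/2\}$ and let $w=(w_k)$ be a sequence in $[0,1]$. With the convention $0^0=1$, we define $L_{\theta,w}$ as the completion of $c_{00}$ under the norm
\begin{equation}\label{eq:norm}
\Vert a\Vert=\big(\Vert Ra\Vert_G^2+\Vert wa\Vert_2^2\big)^{1/2},\qquad
(Ra)_n=\Big(\sum_{k=1}^\infty\theta^{2|n-k|}a_k^2\Big)^{1/2}.
\end{equation}
We have $1\le\Vert Re_k\Vert_G\le3$, so the unit vectors form a semi-normalized $1$-unconditional basis. For every $d$, the space $L_{\theta,w}(d)\oplus_2\ell_2$ embeds isometrically into $G(\ell_2)\oplus_2\ell_2$. It is therefore superreflexive and has type $2$.

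The purpose of the choice $\theta=1/2$ is to make the shift bounded. The rigidity of $G$ survives at large distances.

\begin{lemma}\label{lem:rigid}
Let $(x_i)$ be a semi-normalized sequence in $L_{\theta,w}$ supported on finite intervals $A_1<A_2<\cdots$. Suppose that $\Vert wx_i\Vert_2\to0$ and, if $\theta=1/2$, that $\min A_{i+1}-\max A_i\to\infty$. Then $(x_{2i-1})$ and $(x_{2i})$ are not equivalent.
\end{lemma}

\begin{proof}
Keeping only a subsequence of the pairs $(x_{2i-1},x_{2i})$, we may assume that $\sum_i\Vert wx_i\Vert_2<\infty$ and, if $\theta=1/2$, that $\min A_{i+1}-\max A_i>2i+1$.

Let $f_i=Rx_i$, and let $g_i$ be the restriction of $f_i$ to the points at distance at most $i$ from $A_i$. The vectors $g_i$ are nonzero and successive. If $\theta=0$ then $g_i=f_i$. If $\theta=1/2$ then $f_i$ is halved at each step away from $A_i$, and $\Vert f_i\Vert_\infty\le\Vert x_i\Vert$. In both cases $\Vert f_i-g_i\Vert_G\le2^{1-i}\Vert x_i\Vert$. Thus the numbers $\eta_i=\Vert f_i-g_i\Vert_G+\Vert wx_i\Vert_2$ are summable. Since $R(\sum_ia_ix_i)=(\sum_ia_i^2f_i^2)^{1/2}$,
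\[
\Big\Vert\sum_ia_ig_i\Big\Vert_G\le\Big\Vert\sum_ia_ix_i\Big\Vert\le\Big\Vert\sum_ia_ig_i\Big\Vert_G+\sum_i|a_i|\eta_i .
\]
It follows first that $(g_i)$ is semi-normalized, and then that it is equivalent to $(x_i)$. Now apply Lemma~\ref{lem:G}.
\end{proof}

\begin{lemma}\label{lem:unrelated}
If $w_k\to0$, then for every $d$ the basis $\BB(d)$ of $L_{\theta,w}(d)$ is unrelated to $\EE$.
\end{lemma}

\begin{proof}
An infinite subbasis contains vectors at levels $k_1<k_2<\cdots$ with $k_{i+1}-k_i\to\infty$. These form a sequence equivalent to $(e_{k_i})$, which by Lemma~\ref{lem:rigid} is not equivalent to $\EE$.
\end{proof}

\begin{lemma}\label{lem:weight}
For each $\theta$ there is a null sequence $w$ in $(0,1]$, with $w_k/2\le w_{k+1}\le w_k$ for all $k$, such that $L_{\theta,w}$ has a complemented subspace isomorphic to $\ell_2$.
\end{lemma}

\begin{proof}
By $2$-convexity, $\Vert Ra\Vert_G\le3\Vert a\Vert_2$. By Lemma~\ref{lem:unrelated} with $w=0$, these two norms are not equivalent on any tail of $c_{00}$. Hence there are a partition of $\NN$ into finite intervals $I_1<I_2<\cdots$ and vectors $z_r$ supported on $I_r$ such that
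\[
\Vert Rz_r\Vert_G\le2^{-r}\Vert z_r\Vert_2=1.
\]
Let $w=2^{-r}$ on $I_r$. The vectors $wz_r$ are orthonormal, and $2$-convexity gives $\Vert\sum_rc_rz_r\Vert^2\le2\sum_rc_r^2$. The map $a\mapsto(\langle wa,wz_r\rangle)_r$ is a contraction from $L_{\theta,w}$ into $\ell_2$, and it is a left inverse of $c\mapsto\sum_rc_rz_r$.
\end{proof}

From here to the end of Section~\ref{sec:countable}, $w$ is given by Lemma~\ref{lem:weight} and $L=L_{\theta,w}$. The formula
\[
\kappa(x,h)=\big((w_kQ_kx)_k,\,h\big)
\]
defines a one-to-one contraction from $L(d)\oplus_2\ell_2$ into a Hilbert space.

\begin{lemma}\label{lem:hilbert}
An unconditional basic sequence $(y_j)$ in $L(d)\oplus_2\ell_2$ with $\inf_j\Vert\kappa y_j\Vert>0$ is equivalent to $\EE_m$ for some $m\le\infty$.
\end{lemma}

\begin{proof}
By the parallelogram law and type $2$,
\[
\sum_ja_j^2\lesssim\Av\Big\Vert\sum_j\varepsilon_ja_j\kappa y_j\Big\Vert^2\le\Av\Big\Vert\sum_j\varepsilon_ja_jy_j\Big\Vert^2\lesssim\sum_ja_j^2.\qedhere
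\]
\end{proof}

Rosenthal's space $X_p$ has complemented block bases whose weights decrease to zero as slowly as we please. The main point of our construction is that nothing of this intermediate kind is complemented in $L(d)$.

\begin{proposition}\label{prop:dichotomy}
Let $(y_j)$ be a complemented unconditional basic sequence in $L(d)\oplus_2\ell_2$. Then $(y_j)\sim\BB(d')\oplus\EE_m$, where $0\le m\le\infty$ and $d'\le sd$ for some $s\in\NN$.
\end{proposition}

\begin{proof}
It suffices to show that the positive numbers
\[
\mu_j=\max\Big\{\max_k|\varphi_j(k)|,\ \Vert\kappa y_j\Vert\Big\}
\]
are bounded below by some $\delta>0$. Indeed, Lemma~\ref{lem:peak} then applies to the vectors with $\max_k|\varphi_j(k)|\ge\delta$, and Lemma~\ref{lem:hilbert} applies to the remaining ones.

Assume the contrary. Passing to a subsequence, we have $\mu_j\to0$. The component of $y_j$ in the summand $\ell_2$ then tends to zero, whence $\varphi_j(\NN)\to1$.

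Fix $N\in\NN$, and let $j$ be so large that $\mu_j\le1/(10N)$ and $\varphi_j(\NN)>9/10$. The sums $\sigma(n)=\sum_{N<k\le n}\varphi_j(k)$ converge to a limit greater than $4/5$. Let $n$ be the first integer with $\sigma(n)\ge1/4$. Then
\[
\sigma(n+N)\le\frac14+\frac{N+1}{10N}<\frac12 .
\]
Pick $n'>n+N$ with $\sigma(n')\ge4/5$. The intervals $A=(N,n]$ and $A'=(n+N,n']$ satisfy $\varphi_j(A)\ge1/4$ and $\varphi_j(A')\ge1/4$.

Repeat this step with rapidly increasing values of $N$. We obtain a subsequence, still denoted by $(y_j)$, and intervals $A_1<A_1'<A_2<A_2'<\cdots$ whose gaps tend to infinity, such that $\varphi_j(A_j)\ge1/4$ and $\varphi_j(A_j')\ge1/4$. By Lemma~\ref{lem:cut}, the sequences $u_j=Q_{A_j}y_j$ and $v_j=Q_{A_j'}y_j$ are both equivalent to $(y_j)$. So $(\hat u_j)$ and $(\hat v_j)$ are equivalent semi-normalized sequences in $L$. Since $\Vert w\hat u_j\Vert_2$ and $\Vert w\hat v_j\Vert_2$ are at most $\mu_j$, this contradicts Lemma~\ref{lem:rigid}.
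\end{proof}

\begin{theorem}\label{thm:two}
Let $\theta=1/2$, let
\[
X=\Big(\bigoplus_{k=1}^\infty\ell_2^{2^k}\Big)_L,
\]
and let $\BB$ be its canonical basis. Then $X$ is superreflexive, is isomorphic to its square, and has exactly two unconditional bases up to equivalence and permutation, namely $\BB$ and $\BB\oplus\EE$.
\end{theorem}

\begin{proof}
Put $d=(2^k)_k$. We check the hypotheses of Theorem~\ref{thm:scheme} with $\ZB=\EE$, for which $h=1$.

Shifting a sequence $a$ one place to the right changes each entry of $Ra$, as well as $\Vert wa\Vert_2$, by a factor between $1/2$ and $2$. Since $2d_k=d_{k+1}$, the basis $\BB(2d)\sim\BB^2$ is permutatively equivalent to the part of $\BB$ on the levels $k\ge2$. By Theorem~\ref{thm:SB}, $\BB^2\sim\BB$. This gives (i).

Since $L$ is complemented in $X$, condition (ii) follows from Lemmas~\ref{lem:weight} and \ref{lem:unrelated}.

As for (iii), let $\VV=\BB(d')$ with $d'\le d$. An unconditional basis $\UU$ of $L(d')\oplus\ell_2^m$ is complemented in $L(d')\oplus_2\ell_2$. By Proposition~\ref{prop:dichotomy}, $\UU\sub\BB(sd')\oplus\EE\sim(\VV\oplus\EE)^s$ for some $s$.
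\end{proof}

\section{A Banach space with countably many unconditional bases}\label{sec:countable}

\noindent We now take $\theta=0$, so that $L$ is the intersection of $G$ with a weighted $\ell_2$-space. Its basis is no longer equivalent to its square, and we determine the multiplicities by a trace argument.

\begin{lemma}\label{lem:trace}
Let $\theta=0$, and let $d$ and $d'$ be bounded. If $L(d)\oplus\ell_2\approx L(d')\oplus\ell_2$, then $d_k=d_k'$ for all large $k$.
\end{lemma}

\begin{proof}
Let $T$ be an isomorphism of the first space onto the second, let $S=T^{-1}$, and let $Q_k'$ be the level projections of the second space. We claim that
\begin{equation}\label{eq:diag}
e_{k,i}^*(SQ_k'Te_{k,i})\longrightarrow1\quad\text{as }k\to\infty,\text{ uniformly in }i\le d_k.
\end{equation}
Granting this, the trace $\tau_k$ of $Q_kSQ_k'TQ_k$ satisfies $\tau_k-d_k\to0$. But $\tau_k$ is also the trace of $Q_k'TQ_kSQ_k'$, so by symmetry $\tau_k-d_k'\to0$. The lemma follows.

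Suppose that \eqref{eq:diag} fails. Then there are $\varepsilon>0$ and basis vectors $x_j=e_{k_j,i_j}$, with $k_1<k_2<\cdots$, for which the complemented sequence $y_j=Tx_j$, with projecting functionals $y_j^*=e_{k_j,i_j}^*\circ S$, satisfies $|\varphi_j(k_j)-1|\ge5\varepsilon$. By Lemmas~\ref{lem:hilbert} and \ref{lem:unrelated}, $\Vert\kappa y_j\Vert\to0$. Hence $\varphi_j(\NN)\to1$. Passing to a subsequence, either $|\varphi_j([1,k_j))|\ge2\varepsilon$ for all $j$, or $|\varphi_j((k_j,\infty))|\ge2\varepsilon$ for all $j$.

By \eqref{eq:count}, $\varphi_j(k)\to0$ for each fixed $k$. So, after a further extraction, there are finite intervals $A_j$, always on the same side of $k_j$, such that $|\varphi_j(A_j)|\ge\varepsilon$ and the sets $A_j\cup\{k_j\}$ are successive. Put $u_j=Q'_{A_j}y_j$. By Lemma~\ref{lem:cut}, $(\hat u_j)$ is equivalent to $(y_j)$, hence to the sequence $(e_{k_j})$ in $L$. Since $\Vert w\hat u_j\Vert_2\le\Vert\kappa y_j\Vert\to0$ and $w_{k_j}\to0$, this contradicts Lemma~\ref{lem:rigid}.
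\end{proof}

For $n\in\ZZ$ let $\BB_n=(e_k)_{k>-n}$, where the vectors $e_k$ with $k\le0$ are taken from a copy of $\ell_2$ added to $L$. Thus $\BB_0$ is the basis of $L$, and $\BB_n$ is obtained from it by adding or deleting $|n|$ vectors.

\begin{theorem}\label{thm:countable}
Let $\theta=0$. Then $L$ is a weak Hilbert space and $\nu(L)=\aleph_0$. The bases $\BB_n$, $n\in\ZZ$, together with $\BB_0\oplus\EE$, list its unconditional bases without repetition.
\end{theorem}

\begin{proof}
The space $L$ is weak Hilbert because it embeds into $G\oplus\ell_2$ (see \cite{Pis}). By Lemma~\ref{lem:weight}, $L\approx L\oplus\ell_2$. In particular $L$ is isomorphic to its hyperplanes, so every basis in the list is equivalent to a basis of $L$.

Let $\UU$ be an unconditional basis of $L$. By Proposition~\ref{prop:dichotomy}, $\UU\sim\BB(d')\oplus\EE_m$ with $d'$ bounded. By Lemma~\ref{lem:trace}, $d_k'=1$ for large $k$. If $m=\infty$, then $\UU\sim\BB_0\oplus\EE$. Otherwise $\UU\sim\BB_n$ with $n=m+\sum_k(d_k'-1)$.

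By Lemma~\ref{lem:unrelated}, no $\BB_n$ is permutatively equivalent to $\BB_0\oplus\EE$. Suppose that a bijection $\pi\colon\{k>-n\}\to\{k>-n'\}$ implements $\BB_n\sim\BB_{n'}$, where $n\ne n'$. A count shows that $\pi$ cannot fix all large integers. So there are integers $k_j$ such that the pairs $\{k_j,\pi(k_j)\}$ are successive subsets of $\NN$ and the differences $\pi(k_j)-k_j$ are nonzero and of the same sign. The equivalence of $(e_{k_j})$ and $(e_{\pi(k_j)})$ contradicts Lemma~\ref{lem:rigid}.
\end{proof}

\section{Quasi-Banach spaces with a prescribed number of unconditional bases}\label{sec:quasi}

\noindent In the absence of local convexity, $\ell_p$ can play the role of $G$, and there are more choices for $Z$. A block basic sequence is here a sequence of finitely and disjointly supported vectors $u_j$. It is \emph{well complemented} if it has projecting functionals such that the support of each $u_j^*$ is contained in that of $u_j$. We need the following extension of a theorem of Casazza and Kalton \cite{CK}.

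\begin{theorem}[{\cite[Theorem 3.4]{AKL}; see \cite[Lemmas 3.5 and 3.7]{AA}}]\label{thm:AKL}
Let $\BB$ be an unconditional basis of a quasi-Banach space $X$. Suppose that $\BB$ is $p$-convex for some $p>0$ and dominates the unit vector basis of $\ell_1$, so that the Banach envelope of $X$ is $\ell_1$. Then every unconditional basis of $X$ is permutatively equivalent to a well complemented block basic sequence of $\BB^s$ for some $s\in\NN$.
\end{theorem}

\subsection{Bases with finitely many subbases}
For a word $\alpha=(\alpha_1,\dots,\alpha_h)$ in the letters $1/2$ and $1/3$, let $\ell_\alpha=\ell_{\alpha_1}(\ell_{\alpha_2}(\cdots\ell_{\alpha_h}))$. The empty word corresponds to the scalars. We think of the indices $r\in\NN^h$ as the leaves of a tree whose nodes are their initial segments. Let $q_i=1/2$ for $i$ odd and $q_i=1/3$ for $i$ even. For $h\ge1$ let $\ZB_h$ be the subbasis of the canonical basis of $\ell_{(q_1,\dots,q_h)}$ indexed by
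\[
R_h=\{r\in\NN^h\colon r_i\le r_1\text{ for all }i\}.
\]
In particular, $\ZB_1$ is the basis of $\ell_{1/2}$.

Call a set of leaves \emph{locally finite} if it has finitely many elements for each value of $r_1$. Relabelling $r_1$ shows that every locally finite subbasis $\WW$ in $\ell_{(q_1,\dots,q_h)}$ satisfies $\WW\sub\ZB_h$. Consequently $\ZB_h^2\sim\ZB_h$ and $\ZB_h\sub\ZB_{h+1}$.

\begin{lemma}\label{lem:tree}
Every infinite subbasis of $\ZB_h$ is permutatively equivalent to exactly one of $\ZB_1,\dots,\ZB_h$.
\end{lemma}

\begin{proof}
We prove existence by induction, the case $h=1$ being clear. Let $h\ge2$, and let $\WW$ be indexed by $A\subseteq R_h$. Declare a leaf \emph{$k$-full} if it belongs to $A$, and any other node $k$-full if it has at least $k$ children that are $k$-full. If for every $k$ there are infinitely many $k$-full nodes of length one, then $\ZB_h\sub\WW$, and so $\WW\sim\ZB_h$.

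Otherwise, fix $k$ for which there are finitely many such nodes, and set aside the finitely many leaves that extend them. For each remaining $r\in A$, let $i\ge2$ be the least integer such that all the initial segments of $r$ of length at least $i$ are $k$-full. The node $(r_1,\dots,r_{i-1})$ has fewer than $k$ children that are $k$-full. Colour $r$ by $i$ and by the position of $(r_1,\dots,r_i)$ among those children. There are finitely many colours.

Within a colour class, $r_i$ is determined by $r_1,\dots,r_{i-1}$, so that the $i$th coordinate and the $i$th letter can be deleted without changing the quasi-norm. If $i=h$ we are left with the word $(q_1,\dots,q_{h-1})$. If $i<h$, the equal letters $q_{i-1}$ and $q_{i+1}$ merge, and we are left with $(q_1,\dots,q_{h-2})$. In both cases the class remains locally finite. Hence $\WW\sub\ZB_{h-1}^t\sim\ZB_{h-1}$ for some $t$, and the induction hypothesis applies.

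For uniqueness, write $\gamma\preceq\beta$ if the bases of $\ell_\gamma$ restricted to $\{1,\dots,N\}^{|\gamma|}$, $N\in\NN$, are uniformly permutatively equivalent to subbases in $\ell_\beta$. Let $\beta'$ denote $\beta$ without its first letter. We claim that, for nonempty words,
\begin{equation}\label{eq:words}
\gamma\preceq\beta\ \text{ and }\ \gamma_1\ne\beta_1\quad\Longrightarrow\quad\gamma\preceq\beta'.
\end{equation}
Colour each leaf of $\{1,\dots,N\}^{|\gamma|}$ by the first coordinate of its image. If $m$ leaves have distinct first coordinates and distinct colours, they span $\ell_{\gamma_1}^m$ while their images span $\ell_{\beta_1}^m$. So $m\le m_0$, where $m_0$ is independent of $N$. Take a maximal set of this kind. The leaves whose first coordinate does not appear in it use at most $m_0$ colours. If $N\ge m_0(k+1)$, the pigeonhole principle, applied from the leaves to the root, gives a monochromatic subtree in which every inner node has $k$ children. Its image lies in a single copy of $\ell_{\beta'}$. This proves \eqref{eq:words}.

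Let $\alpha$ be an alternating word of length at least two, and suppose that $\alpha\preceq\beta$. Then also $\alpha'\preceq\alpha\preceq\beta$, and one of $\alpha$ and $\alpha'$ starts with a letter other than $\beta_1$. By \eqref{eq:words}, $\alpha'\preceq\beta'$. No nonempty word is $\preceq$ the empty word, so iteration gives $|\alpha|\le|\beta|$. Thus $\ZB_i\sub\ZB_j$ implies $i\le j$.
\end{proof}

\subsection{The spaces $X_h$}
Fix $h\ge1$, and put $p=1/4$ and $Z=[\ZB_h]$. The space $Z$ is $p$-convex with constant one, and $\Vert c\Vert_{1/2}\le\Vert c\Vert_Z\le\Vert c\Vert_p$. Choose pairwise disjoint sets $A_r$, $r\in R_h$, with $|A_r|=2^{r_1}$. Put
\[
z_r=|A_r|^{-1}\mathbf 1_{A_r},\qquad Jc=\sum_rc_rz_r,\qquad Mx=\Big(\sum_{i\in A_r}x_i\Big)_{r\in R_h}.
\]
Let $X_h$ be the completion of $c_{00}(\bigcup_rA_r)$ under the $p$-norm
\begin{equation}\label{eq:quasi}
\Vert x\Vert=\inf\big\{(\Vert y\Vert_p^p+\Vert c\Vert_Z^p)^{1/p}\colon|x|\le y+Jc\big\},
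\end{equation}
where $y$ and $c$ are nonnegative and finitely supported. Since $\Vert x\Vert_1\le\Vert x\Vert\le\Vert x\Vert_p$, the unit vectors form a normalized $1$-unconditional basis $\BB$ which dominates the basis of $\ell_1$. The lattice $X_h$ is $p$-convex, because $|x_l|\le y_l+Jc_l$ for all $l$ implies
\[
\Big(\sum_l|x_l|^p\Big)^{1/p}\le2^{1/p}\bigg(\Big(\sum_ly_l^p\Big)^{1/p}+J\Big(\Big(\sum_lc_l^p\Big)^{1/p}\Big)\bigg).
\]
The map $J\colon Z\to X_h$ is a contraction. So is $M\colon X_h\to Z$, since $|x|\le y+Jc$ gives $|Mx|\le My+c$, and $\Vert My\Vert_Z\le\Vert My\Vert_p\le\Vert y\Vert_p$. As $MJ$ is the identity, $Z$ is isomorphic to a complemented subspace of $X_h$.

\begin{lemma}\label{lem:quasibasic}
The basis $\BB$ is permutatively equivalent to its square and is unrelated to $\ZB_h$.
\end{lemma}

\begin{proof}
The map $\sigma(r)=(r_1+1,r_2,\dots,r_h)$ induces an isometric embedding of $Z$ into itself, and $|A_{\sigma(r)}|=2|A_r|$. Map each $A_r$ bijectively onto one half of $A_{\sigma(r)}$. By \eqref{eq:quasi}, this multiplies the quasi-norm by a factor between $1$ and $2$. The two halves give disjoint copies of $\BB$, so $\BB^2\sim\BB$ by Theorem~\ref{thm:SB}.

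Every infinite subbasis of $\BB$ contains vectors $e_{i_t}$, with $i_t\in A_{r(t)}$, such that $\sum_{t=1}^\infty|A_{r(t)}|^{-p}\le1$. If $\sum_t|a_t|e_{i_t}\le y+Jc$, then
\[
\sum_t|a_t|^p\le\Vert y\Vert_p^p+\Vert c\Vert_\infty^p\le\Vert y\Vert_p^p+\Vert c\Vert_Z^p.
\]
Hence $(e_{i_t})$ is equivalent to the basis of $\ell_{1/4}$. No subbasis of $\ZB_h$ has this property, because $\Vert c\Vert_Z\le\Vert c\Vert_{1/3}$.
\end{proof}

\begin{proposition}\label{prop:quasi}
The pair $(\BB,\ZB_h)$ satisfies condition \textup{(iii)} of Theorem~\ref{thm:scheme}.
\end{proposition}

\begin{proof}
Let $\VV$, $\WW$ and $\UU$ be as in that condition. We may assume that $\UU$ is infinite. By Theorem~\ref{thm:AKL}, we can replace $\UU$ with a well complemented block basic sequence $(u_j)$ of $(\VV\oplus\WW)^s$. Let $C\ge1$ be larger than all $\Vert u_j\Vert$ and $\Vert u_j^*\Vert$. We will use the elementary inequality
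\begin{equation}\label{eq:holder}
\Vert t\Vert_1^2\le\Vert t\Vert_\infty\Vert t\Vert_{1/2}.
\end{equation}
Put $\delta=(4sC)^{-2}$. For each $j$ we select a vector $v_j$ with $|v_j|\le|u_j|$ and $|u_j^*(v_j)|\ge\delta$, which is of one of the following kinds:
\begin{enumerate}
\item[(a)] a multiple of a basis vector;
\item[(b)] a vector in one of the copies of $[\VV]$ such that $|v_j|\le Cz_{r(j)}$ for some $r(j)\in R_h$.
\end{enumerate}

One of the $2s$ components of $u_j$, call it $u$, satisfies $|u_j^*(u)|\ge1/(2s)$. If $u$ lies in a copy of $[\WW]$, put $u'=u$ and $u''=0$. If it lies in a copy of $[\VV]$, use \eqref{eq:quasi} to write $u=u'+u''$, where $|u'|+|u''|=|u|$, $\Vert u'\Vert_p\le C$, $|u''|\le Jc$ and $\Vert c\Vert_Z\le C$. In both cases $\Vert u'\Vert_{1/2}\le C$.

Suppose that $|u_j^*(u')|\ge1/(4s)$. The numbers $t_i=|u_j^*(u_i'e_i)|$ then satisfy $\Vert t\Vert_1\ge1/(4s)$ and $\Vert t\Vert_{1/2}\le C^2$. By \eqref{eq:holder}, some $t_i$ is at least $\delta$, and we take $v_j=u_i'e_i$. Otherwise $|u_j^*(u'')|\ge1/(4s)$. The numbers $t_r=|u_j^*(\mathbf 1_{A_r}u'')|\le Cc_r$ then satisfy the same two bounds. So some $t_r$ is at least $\delta$, and we take $v_j=\mathbf 1_{A_r}u''$.

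The sequence $(u_j)$ dominates $(v_j)$ because $|v_j|\le|u_j|$. The projection onto $[u_j]$ sends $v_j$ to $u_j^*(v_j)u_j$, so $(v_j)$ dominates $(u_j)$. Thus the two sequences are equivalent. The vectors of kind (a) are semi-normalized multiples of distinct vectors of $(\VV\oplus\WW)^s$.

The vectors of kind (b) are disjointly supported and satisfy $\Vert v_j\Vert_1\ge\delta/C$. Hence, within one copy of $[\VV]$, at most $C^2/\delta$ of them share a value of $r(j)$. Partition them into finitely many families, each lying in one copy of $[\VV]$, on which $j\mapsto r(j)$ is one-to-one. On such a family the contractivity of $M$ and $J$ gives
\[
\frac\delta C\Big\Vert\sum_ja_je_{r(j)}\Big\Vert_Z\le\Big\Vert M\Big(\sum_j|a_j|\,|v_j|\Big)\Big\Vert_Z\le\Big\Vert\sum_ja_jv_j\Big\Vert\le C\Big\Vert\sum_ja_je_{r(j)}\Big\Vert_Z.
\]
Altogether, $\UU\sub(\VV\oplus\WW)^s\oplus\ZB_h^{s'}\sub(\VV\oplus\ZB_h)^{s+s'}$ for some $s'\in\NN$.
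\end{proof}

\begin{theorem}\label{thm:n}
For every $n\ge2$, the quasi-Banach space $X_{n-1}$ has exactly $n$ unconditional bases up to equivalence and permutation, namely
\[
\BB,\quad\BB\oplus\ZB_1,\quad\dots,\quad\BB\oplus\ZB_{n-1}.
\]
\end{theorem}

\begin{proof}
Let $h=n-1$. By Lemma~\ref{lem:tree}, the infinite subbases of $\ZB_h$ fall into $h$ classes, and each of them is permutatively equivalent to its square. We have seen that $Z$ embeds complementably in $X_h$. Lemma~\ref{lem:quasibasic} and Proposition~\ref{prop:quasi} supply the remaining hypotheses of Theorem~\ref{thm:scheme}.
\end{proof}

\end{document}
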